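\documentclass[11pt, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Weyl}{\mathsf{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Bounds on cusp forms for Chevalley groups]{Bounds on cusp forms and Whittaker functions for Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
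We determine the mean square of the global sup-norms of Maass cusp forms on a simple Chevalley group, excluding five small types, up to an error in the exponent that is linear in the rank. Outside type $A$ and three small cases, we show that on average the sup-norm of a cusp form has the same order as that of its Whittaker function. For $G_2$ and well-spaced parameters we obtain the exact order $\lambda^{8/3}$ of the root mean square, where $\lambda$ is the Laplace eigenvalue. We also raise the Brumley--Templier lower bound for the $\mathrm{GL}(n)$ Whittaker function by a linear term in the exponent along a ray of parameters.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the global sup-norm of Maass cusp forms on a simply connected simple Chevalley group $\G$, such as $\mathrm{SL}_n$, $\mathrm{Sp}_{2g}$ or $G_2$. Let $G=\G(\R)=UAK$ be the standard Iwasawa decomposition, and put $\Gamma=\G(\Z)$, $\Gamma_U=\Gamma\cap U$ and $X=\Gamma\backslash G/K$. We denote by $\alpha_1,\dots,\alpha_r$ the simple roots, by $\Weyl$ the Weyl group, by $N$ the number of positive roots and by $d=N+r$ the dimension of $X$. An invariant metric identifies the Lie algebra $\fa$ of $A$ with its dual. On $A$ we use the coordinates $y_j=a^{\alpha_j}$, and $A(Y)$ is the set where all $y_j\geq Y$. Following Brumley and Templier \cite{BT}, we set
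\[
c=c(\G)=\frac12\sum_{\alpha>0}(\operatorname{ht}\alpha-1).
\]
For example, $c(\mathrm{SL}_n)=n(n-1)(n-2)/12$, $c(\mathrm{Sp}_{2g})=g(g-1)(4g+1)/12$ and $c(G_2)=5$.

Let $\cB$ be any orthonormal basis of $L^2_{\rm cusp}(X)$ consisting of joint eigenfunctions of the invariant differential operators. A form $\phi\in\cB$ has a Langlands parameter $\mu=\mu_\phi\in\fa_\C/\Weyl$, which is purely imaginary in the tempered case, and a Laplace eigenvalue $\lambda_\phi$. We write
\[
T_\mu=\max(3,\lambda_\phi^{1/2}),\qquad \cB(T)=\{\phi\in\cB: T_{\mu_\phi}\leq T\}.
\]
By the Weyl law \cite{Do,LV} we have $\#\cB(T)\asymp T^d$. In all statements $T$ is large and the implied constants may depend on $\G$. Our first result is the following.

\begin{theorem}\label{thm:main}
Assume that $\G$ is not of type $A_1,A_2,A_3,A_4$ or $B_2=C_2$. Then
\begin{equation}\label{eq:main}
T^{c}\ll\Bigl(\frac1{\#\cB(T)}\sum_{\phi\in\cB(T)}\norm\phi_\infty^2\Bigr)^{1/2}\ll T^{c+r/2}.
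\end{equation}
If $-1\in\Weyl$, the left-hand side can be replaced by $T^{c+r/6}$. Moreover, every $\phi\in\cB(T)$ satisfies $\norm\phi_\infty\ll T^{c+d/2}$.
\end{theorem}

In particular, $\norm\phi_\infty\leq VT^{c+r/2}$ holds for all but a proportion $O(V^{-2})$ of the forms in $\cB(T)$. We also have $c\geq d/2$ in all these cases (Lemma~\ref{lem:roots}), so H\"ormander's local bound $T^{(d-1)/2}$ fails globally on each of these spaces. This includes the Siegel modular varieties of every genus $g\geq3$.

For most groups the gap in \eqref{eq:main} is a purely local matter. For $m\in\Z^r$ let $\chi_m(u)=\exp(2\pi i\sum_j m_ju_j)$, where $u_j$ is the coordinate of $u\in U$ at $\alpha_j$, and let $\one=(1,\dots,1)$. Up to a scalar there is a unique nonzero joint eigenfunction $W_\mu$ on $G/K$ of moderate growth that has parameter $\mu$ and transforms by $\chi_\one$ under $U$ \cite{Sh,Wa}. We normalize it by
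\begin{equation}\label{eq:normalization}
\int_{A(T_\mu/\log T_\mu)}|W_\mu(a)|^2\,da=T_\mu^{2c}.
\end{equation}
For $\mathrm{SL}_n$ and tempered well-spaced $\mu$, this agrees up to a bounded factor with the normalization of the Jacquet--Whittaker function $\mathcal W_\mu$ in \cite{BHM,BT,FT} (see Section~\ref{sec:chebyshev}).

\begin{theorem}\label{thm:comparison}
Assume that $\G$ is of type $B_r$ $(r\geq4)$, $C_r$ $(r\geq3)$, $D_r$ $(r\geq5)$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$. Then
\[
\frac1{\#\cB(T)}\sum_{\phi\in\cB(T)}\frac{\norm\phi_\infty^2}{\norm{W_{\mu_\phi}}_\infty^2}\asymp1,
\]
where a term is read as $0$ if $W_{\mu_\phi}$ is unbounded.
\end{theorem}

No form is assumed to be tempered, generic or a Hecke eigenform here. For $G_2$ we can also solve the local problem, and we obtain the exact order.

\begin{theorem}\label{thm:G2}
Let $\G$ be of type $G_2$, and let $\Omega$ be a compact subset of the open Weyl chamber with nonempty interior. Then
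\[
\Bigl(\frac1{T^8}\sum_{\phi\in\cB,\ \mu_\phi\in iT\Omega}\norm\phi_\infty^2\Bigr)^{1/2}\asymp_\Omega T^{16/3}.
\]
\end{theorem}

The sum has $\asymp T^8$ terms by \cite{FM}. For comparison, these forms are $O(T^3)$ on any fixed compact set \cite{Sa}.

Earlier work on the size of Maass forms in the cusp in higher rank concerns $\mathrm{GL}(n)$. Brumley and Templier \cite{BT} proved $\norm\phi_\infty\gg T_\mu^{c-\epsilon}$ for Hecke--Maass forms with tempered well-spaced parameters. Blomer, Harcos and Maga \cite{BHM} proved $\norm\phi_\infty\ll T_\mu^{(n^2-2)(n+1)/8+\epsilon}$. Felber and T\'oth \cite{FT} showed that
\[
\norm{\mathcal W_\mu}_\infty\ll T_\mu^{c+\frac23(n-\frac74)+\epsilon}
\]
for tempered well-spaced $\mu$, and asked for a bound on cusp forms whose exponent has the cubic term $n^3/12$ of the lower bound. Theorem~\ref{thm:main} gives this cubic term for every form, and an error of at most $(n-1)/2$ in mean square. The extension of the lower bound to other groups is raised in \cite[Section 1.2]{BT}, where two obstacles are named: cusp forms need not be generic, and the size of their Whittaker coefficients is the subject of the Lapid--Mao conjecture. For upper bounds there is a third, since a cusp form on these groups is not given by a Whittaker expansion.

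Averaging avoids all three. A local estimate, applied twice, bounds the mean square of the sup-norms on each piece of a Siegel set. A convexity argument shows that this bound is largest where all $y_j$ are close to $T$. In that region every cusp form is the sum of its Whittaker coefficients, up to an exponentially small error. The lower bounds come from Poincar\'e series supported in the same region, which we make cuspidal with the operators of Lindenstrauss and Venkatesh \cite{LV}. The finer exponents come from caustics of the Toda lattice, whose role in this problem was found in \cite{BT}.

We do not determine the exact exponent for $\mathrm{GL}(n)$. However, the local analysis shows that a linear term in the bound of \cite{FT} is unavoidable.

\begin{theorem}\label{thm:chebyshev}
Let $n\geq3$ and $\mu_l=2iT\cos\frac{(2l-1)\pi}{2n}$ for $1\leq l\leq n$. Then
\[
\norm{\mathcal W_\mu}_\infty\gg T^{\frac{n(n-1)(n-2)}{12}+\frac14\lfloor\frac{n-1}2\rfloor}.
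\]
\end{theorem}

For $n=3$ this is the bound $T^{3/4}$ of \cite{BT}. For $n\geq4$ it confirms the expectation of \cite{FT} that the optimal exponent is larger than $c$.

\section{Bounds on cusp forms in a Siegel set}\label{sec:siegel}

Write $\delta(a)=\prod_{\alpha>0}a^\alpha=\prod_jy_j^{k_j}$, so that $\sum_jk_j=2c+N$ and the measure on $G/K=UA$ is $\delta(a)^{-1}du\,da$. Let $B_t\subset\fa$ be the ball of radius $t$ about $0$. We put
\[
\cN_t(a)=\Gamma_U\backslash Ua\exp(B_t),\qquad D(a)=T^d\prod_{\alpha>0}\Bigl(1+\frac{a^\alpha}T\Bigr),\qquad Z(a)=\prod_{j=1}^r\frac T{y_j},
\]
and $\norm y=\max_jy_j$, $\norm{my}=\max_j|m_j|y_j$. For fixed $t$, the volume of $\cN_t(a)$ is $\asymp\delta(a)^{-1}$. The Fourier coefficients
\[
W_{\phi,m}(g)=\int_{\Gamma_U\backslash U}\phi(ug)\overline{\chi_m(u)}\,du
\]
vanish by cuspidality unless all $m_j\neq0$, and we only consider such $m$.

We use the following facts from reduction theory \cite{Bo,St}. We have $G=\Gamma UA(1/2)K$. For fixed $Y>0$, only $O(1)$ cosets in $\Gamma_U\backslash\Gamma$ move a given point of $G/K$ into $UA(Y)$. If $Y$ is large and the point lies in $UA(Y)$, these cosets are represented by the integral points of the maximal torus, which lie in $K$. Consequently $\phi\in\cB$ has $L^2$-norm $O(1)$ on $\Gamma_U\backslash UA(Y)$. For $F$ supported in this set, Bessel's inequality applied to its Poincar\'e series gives
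\begin{equation}\label{eq:bessel}
\sum_{\phi\in\cB}\Bigl|\int_{\Gamma_U\backslash G/K}\phi\overline F\Bigr|^2\ll\norm F_2^2.
\end{equation}
In this section $Y$ is fixed and $a\in A(Y)$.

\begin{lemma}\label{lem:local}
Let $F$ be a joint eigenfunction on $\Gamma_U\backslash G/K$ with the parameter of some form in $\cB(T)$. Then
\begin{equation}\label{eq:meanvalue}
|F(ua)|^2\ll D(a)\int_{\cN_1(a)}|F|^2.
\end{equation}
Moreover, uniformly in $u$ and $m$,
\begin{equation}\label{eq:kernel}
\sum_{\phi\in\cB(T)}|\phi(ua)|^2\ll D(a),\qquad \sum_{\phi\in\cB(T)}|W_{\phi,m}(a)|^2\ll T^r\delta(a).
\end{equation}
\end{lemma}

\begin{proof}
Let $k(z,z')$ be $1$ if the points $z,z'\in G/K$ are within distance $1/(2T)$ and $0$ otherwise, and put $k_z(z')=\sum_{\gamma\in\Gamma_U}k(z,\gamma z')$. Then $\int k_zF=\hat k(\mu)F(z)$, where $\hat k(\mu)$ is the integral of the spherical function $\varphi_\mu$ over the ball of radius $1/(2T)$. Now $\varphi_\mu$ is the matrix coefficient of a unit spherical vector in a unitary representation, so its gradient has length at most $\lambda_\phi^{1/2}\leq T$. Hence $|\varphi_\mu-1|\leq1/2$ on the ball, and $|\hat k(\mu)|\gg T^{-d}$.

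Suppose that $z'=u'a'$ and $\gamma z'$ are both within $1/(2T)$ of $z=ua$. Then $(u'a')^{-1}\gamma u'a'\in U$ is at distance $O(1/T)$ from the identity, so the $\alpha$-coordinate of $\operatorname{Ad}(u')^{-1}\log\gamma$ is $O(a^\alpha/T)$. The set $\log\Gamma_U$ lies in a lattice spanned by root vectors, and $\operatorname{Ad}(u')$ is unipotent and triangular with respect to the height. Choosing the coordinates of $\log\gamma$ in order of height, we get $\norm{k_z}_\infty\ll T^{-d}D(a)$. Since $\norm{k_z}_1\ll T^{-d}$, we have $\norm{k_z}_2^2\ll T^{-2d}D(a)$. The Cauchy--Schwarz inequality gives \eqref{eq:meanvalue}, and \eqref{eq:bessel} gives the first bound in \eqref{eq:kernel}.

For the second bound we replace $k_z$ by $k'=\int_{\Gamma_U\backslash U}k_{ua}\overline{\chi_m(u)}\,du$. Here $\norm{k'}_1\ll T^{-d}$ and $|k'(z')|\leq\int_Uk(ua,z')\,du\ll\delta(a)T^{-N}$. Thus $T^{2d}\norm{k'}_2^2\ll T^r\delta(a)$, and we apply \eqref{eq:bessel} again.
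\end{proof}

The next lemma rests on the Poincar\'e inequality along unipotent orbits, which is the classical way of using cuspidality (cf.\ \cite{Do}).

\begin{lemma}\label{lem:decay}
There are constants $C,c_0>0$ such that the following holds for $\phi\in\cB(T)$.
\begin{enumerate}
\item[(a)] If $\norm y\geq CT$, then $\phi(ua)\ll e^{-c_0\norm y}$ and $W_{\mu_\phi}(a)\ll\norm{W_{\mu_\phi}}_\infty e^{-c_0\norm y}$.
\item[(b)] If $\norm{my}\geq CT$, then $W_{\phi,m}(a)\ll e^{-c_0\norm{my}}$.
\item[(c)] If $\norm y\ll T$ and $Z(a)\ll T^{1-\epsilon}$ for a fixed $\epsilon>0$, then
\[
\phi(ua)=\sum_{\norm{my}\leq CT}\chi_m(u)W_{\phi,m}(a)+O(e^{-c_0T}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:local}. For $x\in\fa$ put $f(u,x)=\delta(e^x)^{-1/2}F(ue^x)$ and $n(x)=\norm{f(\cdot,x)}^2$, with the norm of $L^2(\Gamma_U\backslash U)$. The Laplace equation reads
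\[
\Delta_\fa f=-\sum_{\alpha>0}e^{2\alpha(x)}X_\alpha^2f+(|\rho|^2-\lambda_\phi)f,
\]
where $\Delta_\fa$ is the Euclidean Laplacian, $\rho$ is the half-sum of the positive roots, and the $X_\alpha$ are left-invariant root vector fields on $U$. Suppose that
\begin{equation}\label{eq:gap}
\sum_{\alpha>0}e^{2\alpha(x)}\norm{X_\alpha f}^2\gg M^2\norm f^2\qquad(x\in\log a+B_2),
\end{equation}
with $M/T$ sufficiently large. Then on this ball
\[
\Delta_\fa n\geq2\operatorname{Re}\langle\Delta_\fa f,f\rangle\geq c_1^2M^2n
\]
for some constant $c_1>0$. By comparison with the radial solution of $\Delta_\fa n=c_1^2M^2n$, the mean of $n$ over a sphere of radius $t\in[\frac12,1]$ about $x$ is $\gg e^{c_1M/4}n(x)$. Therefore
\begin{equation}\label{eq:agmon}
n(x)\ll e^{-c_1M/4}\int_{x+B_1}n\qquad(x\in\log a+B_1),
\end{equation}
and \eqref{eq:meanvalue} yields $|F(ua)|^2\ll D(a)e^{-c_1M/4}\int_{\cN_2(a)}|F|^2$.

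If $F$ transforms by $\chi_m$, then \eqref{eq:gap} holds with $M=\norm{my}$. Since $D(a)\ll M^{O(1)}$, this proves (b) and the second part of (a).

Next let $V$ be a normal subgroup of $U$ that is a product of root groups, and assume that $F$ has vanishing constant term along $V$. The orbits of $V$ on $\Gamma_U\backslash U$ form a compact family of compact connected manifolds, and $f$ has mean zero on each. The Poincar\'e inequality gives \eqref{eq:gap} with $M=\min a^\alpha$, the minimum being over the roots of $V$. Taking $F=\phi$ and the unipotent radical of the $j$-th maximal parabolic subgroup, we have $M\gg y_j$, and (a) follows. Taking $F=\phi-\sum_mW_{\phi,m}$ and $V=[U,U]$, we have
\[
M\gg\min_{i\neq j}y_iy_j\gg T^2/Z(a)\gg T^{1+\epsilon}
\]
under the assumptions of (c). Together with (b), this proves (c).
\end{proof}

For $J\subset\{1,\dots,r\}$ let $\Phi_J$ be the set of all roots in the span of $\{\alpha_j:j\in J\}$, and put
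\[
\ell(J)=\sum_{j\in J}k_j-\#\Phi_J,\qquad \ell=\min_{J\neq\emptyset}\ell(J).
\]

\begin{lemma}\label{lem:roots}
For the groups of Theorem~\ref{thm:main} we have $\ell>0$ and $2c\geq d$. For the groups of Theorem~\ref{thm:comparison} we have $\ell>r$.
\end{lemma}

\begin{proof}
Since $\ell(J)$ is additive over the connected components of $J$, we may assume that $J$ is connected, with $s$ elements. In type $A_{n-1}$ we have $k_j=j(n-j)$, so for $n\geq6$
\[
\ell(J)\geq\sum_{j\leq s}j(n-j)-s(s+1)=\frac{s(s+1)(3n-2s-7)}6>0.
\]
In the other classical types $\#\Phi_J\leq2s^2=\sum_{i\leq s}(4i-2)$, and the $k_j$ are
\begin{align*}
B_r&:\quad k_j=j(2r-j),\\
C_r&:\quad k_j=j(2r+1-j)\ \ (j<r),\qquad k_r=r(r+1)/2,\\
D_r&:\quad k_j=j(2r-1-j)\ \ (j<r-1),\qquad k_{r-1}=k_r=r(r-1)/2.
\end{align*}
For $r\geq4$, $r\geq3$ and $r\geq5$ respectively, the $i$-th smallest of these numbers is at least $4i-2$, and the smallest exceeds $r+2$. Hence $\ell(J)\geq\min_jk_j-2>r$.

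For $E_6,E_7,E_8,F_4$ the smallest $k_j$ is $16,27,58,16$, while $\#\Phi_J/s$ is at most the Coxeter number $12,18,30,12$. Treating $s=1$ and $s\geq2$ separately, we get $\ell>r$. For $G_2,B_3,D_4$ the $k_j$ are $(10,6)$, $(5,8,9)$, $(6,10,6,6)$, which gives $\ell=4,3,4$.

Finally, $2c-d=\ell(\{1,\dots,r\})-r$. This is positive if $\ell>r$, and it equals $(n-1)(n+1)(n-6)/6$, $1$ and $0$ in types $A_{n-1}$, $B_3$ and $D_4$.
\end{proof}

\begin{prop}\label{prop:box}
If $\ell>0$ and $\norm y\ll T$, then
\[
\sum_{\phi\in\cB(T)}\sup_{\cN_1(a)}|\phi|^2\ll T^{d+2c+r}\min(T,Z(a))^{-\ell}.
\]
\end{prop}

\begin{proof}
We bound each term by \eqref{eq:meanvalue} and then sum under the integral using \eqref{eq:kernel}. The result is
\[
\ll\frac{D(a)^2}{\delta(a)}\ll T^{d+r}\prod_{\alpha>0}\max\Bigl(\frac{a^\alpha}T,\frac T{a^\alpha}\Bigr).
\]
Changing the $y_j$ by bounded factors, we may write $y_j=T^{\eta_j}$ with $\eta\in[0,1]^r$. The last product is $T^{E(\eta)}$, where $E(\eta)=\sum_{\alpha>0}|\eta(\alpha)-1|$ and $\eta$ is extended linearly from the simple roots. The function $E$ is convex. At the vertex of the cube whose zero coordinates form the set $J$, it equals $2c-\ell(J)$.

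Lay consecutive arcs of lengths $1-\eta_1,\dots,1-\eta_r$ on $\R/\Z$, and let $J$ be the set of arcs containing a uniformly random point. The corresponding random vertex has expectation $\eta$, and $J$ is nonempty with probability $\min(1,\sum_j(1-\eta_j))$. By convexity,
\[
E(\eta)\leq2c-\ell\min\Bigl(1,\sum_j(1-\eta_j)\Bigr).\qedhere
\]
\end{proof}

\section{Bounds on Whittaker functions}\label{sec:toda}

We use the semiclassical calculus \cite{Zw} with $h=1/T$. Let $W$ be a joint eigenfunction with parameter $\mu=iT\nu$ that transforms by $\chi_m$. Fix $a_0\in A$ and put
\begin{equation}\label{eq:psi}
\psi(x)=(\delta^{-1/2}W)(a_0e^x),\qquad b_j=|m_j|\,a_0^{\alpha_j}/T.
\end{equation}
Let $P_1,\dots,P_r$ be homogeneous generators of the invariant polynomials on $\mathfrak g$, and set
\[
L_b(x,\xi)=\xi+\sum_{j=1}^rb_je^{\alpha_j(x)}E_j,\qquad H_i(x,\xi)=P_i(L_b(x,\xi))\qquad(x,\xi\in\fa),
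\]
where $E_j$ is a suitable nonzero element of $\mathfrak g_{\alpha_j}+\mathfrak g_{-\alpha_j}$ orthogonal to the Lie algebra of $K$. We recall the following results of Kostant \cite{Ko1,Ko2} (see also \cite{BT}). The function $\psi$ solves the quantum Toda system
\begin{equation}\label{eq:toda}
\mathcal H_i\psi=P_i(\nu)\psi\qquad(1\leq i\leq r),
\end{equation}
where $\mathcal H_i$ is a semiclassical differential operator, polynomial in $b$ and $h$, with principal symbol $H_i$. The $H_i$ Poisson commute. If all $b_j>0$, then $L_b(x,\xi)$ is regular and the differentials $dH_i$ are everywhere independent. For real $\nu$, the set
\[
\Lambda_{b,\nu}=\{(x,\xi):H_i(x,\xi)=P_i(\nu)\text{ for all }i\}
\]
is Lagrangian wherever the $dH_i$ are independent.

Let $(x_0,\xi_0)$ be such a point of $\Lambda_{b^0,\nu^0}$. For all but finitely many $\kappa\in\R$, this manifold is locally a graph $x=\nabla S(\eta)$ over $\eta=\xi-\kappa x$, near $\eta_0=\xi_0-\kappa x_0$. The same holds for all $(b,\nu)$ close to $(b^0,\nu^0)$, with $S$ depending smoothly on $(b,\nu)$. Put
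\[
\cA\psi=\theta_2(hD)\bigl(\theta_1(x)e^{-i\kappa|x|^2/(2h)}\psi\bigr),\qquad D=-i\nabla,
\]
where $\theta_1,\theta_2$ are cutoffs with small support that equal $1$ near $x_0$ and $\eta_0$. In the next two lemmas $\psi$ solves \eqref{eq:toda}, $B$ is a fixed open ball containing the support of $\theta_1$, and $\norm\psi$ is the norm of $L^2(B)$. The bounds are uniform for $(b,\nu)$ close to $(b^0,\nu^0)$. The first lemma is the usual iterated regularity argument for Lagrangian distributions (cf.\ \cite{GW}).

\begin{lemma}\label{lem:WKB}
We have
\[
\cA\psi(x)=h^{-r/2}\int_\fa e^{i(\langle x,\eta\rangle-S(\eta))/h}g(\eta)\,d\eta,
\]
where $g$ is supported in the support of $\theta_2$ and $\norm g_{C^k}\ll_k\norm\psi$ for all $k$. In a fixed neighborhood of $\eta_0$,
\begin{equation}\label{eq:transport}
g(\eta)=g(\eta_0)\bigl(1+O(|\eta-\eta_0|)\bigr)+O(h\norm\psi).
\end{equation}
\end{lemma}

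\begin{proof}
Conjugating the operators by $e^{i\kappa|x|^2/(2h)}$, we may take $\kappa=0$. We extend $S$ to a compactly supported function and define $g$ by Fourier inversion. The symbol of $M_j=x_j-(\partial_jS)(hD)$ vanishes on $\Lambda_{b,\nu}$ near $(x_0,\xi_0)$, so it is there a combination of the functions $H_i-P_i(\nu)$ with smooth coefficients. By \eqref{eq:toda} we get $M_j\psi=hR_j\psi$ microlocally, with $R_j$ pseudodifferential of order $0$.

For any operator $\cA'$ of order $0$ microsupported in this neighborhood, it follows that $M_j\cA'\psi=h\cA''\psi+O(h^\infty\norm\psi)$, where $\cA''=h^{-1}[M_j,\cA']+\cA'R_j$ is of the same kind. By induction,
\[
\norm{M_{j_1}\cdots M_{j_k}\cA\psi}_2\ll h^k\norm\psi.
\]
The operator $M_j$ acts on $g$ as $ih\partial_j$, so all Sobolev norms of $g$ are $O(\norm\psi)$. Knowing this, stationary phase shows that $R_j$ acts on $g$ as multiplication by its principal symbol at $(\nabla S(\eta),\eta)$, up to $O(h\norm\psi)$. Hence $|\nabla g|\ll|g|+h\norm\psi$ near $\eta_0$, and Gronwall's inequality gives \eqref{eq:transport}.
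\end{proof}

From now on $\cA_0$ denotes the operator $\cA$ with the support of $\theta_2$ shrunk into the neighborhood where \eqref{eq:transport} holds.

\begin{lemma}\label{lem:peak}
Suppose that in suitable linear coordinates
\[
S(\eta_0+\zeta)=S(\eta_0)+\langle\nabla S(\eta_0),\zeta\rangle+O\Bigl(\sum_j|\zeta_j|^{e_j}\Bigr)
\]
with $e_j\geq2$, and put $\beta=\sum_j(\frac12-\frac1{e_j})$. Then
$\norm{\cA_0\psi}_2\ll h^\beta\sup_B|\psi|+h\norm\psi$.
\end{lemma}

\begin{proof}
In the definition of $\cA$, replace $\theta_2(\eta_0+\zeta)$ by $\prod_j\theta(\zeta_j/(\epsilon h^{1/e_j}))$, where $\theta\geq0$ is a fixed bump function. The resulting operator is bounded on $L^\infty$ uniformly in $h$. We evaluate it on $\psi$ at $x=\nabla S(\eta_0)$, using Lemma~\ref{lem:WKB}. For small fixed $\epsilon$ the phase varies by less than $1/10$ on the support, which has volume $\asymp h^{r/2-\beta}$. By \eqref{eq:transport} we obtain $|g(\eta_0)|\ll h^\beta\sup_B|\psi|+h\norm\psi$. On the other hand, Plancherel's theorem and \eqref{eq:transport} give $\norm{\cA_0\psi}_2\ll|g(\eta_0)|+h\norm\psi$.
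\end{proof}

Suppose that $-1\in\Weyl$, so that the $P_i$ are even. The elements $L_b(x,-\xi)$ and $-L_b(x,\xi)$ are conjugate under the adjoint torus, hence the $H_i$ are even in $\xi$. If all $b_j>0$ and $\xi_0=0$, it follows that $(\partial H_i/\partial x_j)$ is invertible. We can therefore take $\kappa=0$ and choose $S$ odd. Thus
\begin{equation}\label{eq:odd}
\text{Lemma~\ref{lem:peak} applies at $\xi_0=0$ with all $e_j=3$ and $\beta=r/6$.}
\end{equation}
For $G_2$ no other point gives a larger exponent.

\begin{prop}\label{prop:G2}
Let $\G$ be of type $G_2$, let $\nu$ lie in a compact set $\Omega$ of regular elements, and let $0\leq b_j\ll1$. Then every solution of \eqref{eq:toda} satisfies
$\sup_{B_1}|\psi|\ll_\Omega T^{1/3}\norm\psi_{L^2(B_2)}$.
\end{prop}

\begin{proof}
Let $\alpha_1$ be the short simple root. In the seven-dimensional representation, $L_b(x,\xi)$ is a symmetric tridiagonal matrix. Its diagonal is $(p_1,p_2,p_3,0,-p_3,-p_2,-p_1)$, where $p_3=\alpha_1(\xi)$, $p_2=(\alpha_1+\alpha_2)(\xi)$ and $p_1=p_2+p_3$. The squares of its off-diagonal entries are $(u,v,2u,2u,v,u)$, where $u$ and $v$ are fixed positive multiples of $b_1^2e^{2\alpha_1(x)}$ and $b_2^2e^{2\alpha_2(x)}$. On $\Lambda_{b,\nu}$ its seven eigenvalues are distinct, since $\nu$ is regular. As generators we take the negatives of the coefficients of $t^5$ and $t$ in $\det(t-L_b)$, namely
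\begin{align*}
H_1&=p_1^2+p_2^2+p_3^2+6u+2v,\\
H_2&=(p_1p_2p_3-up_3-vp_1)^2+4u\bigl((p_1p_2-u)^2+vp_1^2+uv\bigr).
\end{align*}

Let $(x_0,\xi_0)\in\Lambda_{b,\nu}$. We claim that the $dH_i$ are independent there, and that the critical point $\eta_0$ of $\langle x_0,\eta\rangle-S(\eta)$ is of type $A_k$ with $k\leq5$ or of type $D_4$. Its local algebra is that of the intersection of $\Lambda_{b,\nu}$ with $\{x=x_0\}$, that is, of the equations $H_i(x_0,\xi)=P_i(\nu)$ at $\xi_0$. The type is $A_k$ if this algebra is $\R[t]/(t^k)$.

If $uv=0$, the matrix splits into blocks with disjoint spectra. For $u=0$ the equations locally fix $p_1$ and the positive quantity $(p_2-p_3)^2+4v$. For $v=0$ they fix $p_1+p_2$ and the positive quantity $p_3^2+4u$. In both cases the differentials are independent and the type is $A_1$ or $A_2$. In the remaining cases $u,v>0$, and independence is part of Kostant's theorem.

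Suppose that $\xi_0\neq0$. The first equation defines a circle, which we parametrize by
\[
(p_1,-p_3,-p_2)=2R\bigl(\cos\vartheta,\ \cos(\vartheta+\tfrac{2\pi}3),\ \cos(\vartheta-\tfrac{2\pi}3)\bigr),\qquad R>0.
\]
The part of $H_2$ of degree six in $\xi$ is $4R^6\cos^23\vartheta$, and the part of degree four is $4up_1^2p_2^2-2p_1p_2p_3(up_3+vp_1)$. With $s=e^{2i\vartheta}$ we therefore have
\[
R^{-6}s^3\bigl(H_2-P_2(\nu)\bigr)=s^6-R^{-2}(2v+6ue^{-i\pi/3})s^5+\dots+1.
\]
If this polynomial were $(s-s_0)^6$, then $s_0$ would be a sixth root of unity with argument strictly between $-\pi/3$ and $0$. This is impossible, so the type is $A_k$ with $k\leq5$.

Suppose that $\xi_0=0$. Then $S$ is odd, say $S(\xi)=\langle x_0,\xi\rangle+S_3(\xi)+O(|\xi|^5)$ with a cubic form $S_3$. The quadratic terms of the identity $H_1(\nabla S(\xi),\xi)=P_1(\nu)$ show that a directional derivative of $S_3$ is definite. Hence $S_3$ has no nonzero real critical point. A repeated factor of a real binary cubic is real, so $S_3$ has three distinct factors and the type is $D_4$. This proves the claim.

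We now apply Duistermaat's theorem \cite{Du}. Near a simple critical point, and uniformly in any smooth family of nearby phases $\Phi$, it gives $h^{-r/2}\int e^{i\Phi/h}g\ll h^{-\beta}$ for amplitudes $g$ of small support that are bounded in $C^\infty$. Here $\beta=\frac12-\frac1{k+1}$ for $A_k$ and $\beta=\frac13$ for $D_4$. By Lemma~\ref{lem:WKB}, the part of $\psi$ microlocalized near any point of $\Lambda_{b,\nu}$ over $\overline{B_1}$ is $O(h^{-1/3}\norm\psi_{L^2(B_2)})$, locally uniformly in $(b,\nu)$. Away from $\Lambda_{b,\nu}$, including for large $\xi$, one of the equations \eqref{eq:toda} is elliptic, and the contribution is $O(h^\infty\norm\psi_{L^2(B_2)})$. A partition of unity and compactness finish the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Estimation from below}

We first show that a Poincar\'e series supported high in the cusp has a positive proportion of its mass in the cuspidal spectrum. The operator used for this is of the kind introduced in \cite{LV}.

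\begin{lemma}\label{lem:poincare}
If $Y$ is sufficiently large, then for all $f\in C_c^\infty(A(Y))$
\[
\sum_{\phi\in\cB}\Bigl|\int_A\delta^{-1/2}W_{\phi,\one}\overline f\,da\Bigr|^2\asymp\int_A|f|^2\,da.
\]
\end{lemma}

\begin{proof}
Put $F(ua)=\chi_\one(u)\delta(a)^{1/2}f(a)$ and $P(g)=\sum_{\gamma\in\Gamma_U\backslash\Gamma}F(\gamma g)$. The left-hand side is a constant multiple of $\norm{P_{\rm cusp}}_2^2$, and the upper bound is \eqref{eq:bessel}.

Fix a prime $p$ and let $\mathcal X$ be the cocharacter lattice. We use the Satake isomorphism at $p$ and the Abel transform at infinity, extended to compactly supported distributions (see \cite[Sections 3 and 4]{LV}). Identifying $e^\omega\otimes e^{\omega'}$ with the point mass at $(\omega(p),\omega'(p))$, they make $\C[\mathcal X]^\Weyl\otimes\C[\mathcal X]^\Weyl$ act on $C^\infty(X)$. The first factor acts by convolution with compactly supported bi-$K$-invariant distributions, and the second by Hecke operators. The normalized constant term along a parabolic subgroup intertwines this action with the corresponding action for its Levi subgroup.

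Let $\varpi_j\in\mathcal X$ be a nonzero central cocharacter of the $j$-th maximal Levi subgroup, and put
\[
\aleph=\prod_{j=1}^r\prod_{w,w'\in\Weyl}\bigl(e^{w\varpi_j}\otimes e^{w'\varpi_j}-1\bigr).
\]
On the $j$-th constant term, $e^{\varpi_j}\otimes e^{\varpi_j}$ acts as translation by the rational central element $\varpi_j(p)$, that is, trivially. Hence $\aleph P$ is cuspidal. The eigenvalues of $\aleph$ on Hecke--Maass cusp forms are bounded, because the parameters of unitary representations have bounded real parts. Therefore
$\norm{\aleph P}_2\ll\norm{P_{\rm cusp}}_2$.

Write $\aleph=\sum_\omega R_\omega T_\omega$, where $\omega$ runs over dominant cocharacters, $T_\omega$ is the Hecke operator of $\Gamma\omega(p)\Gamma$, and $R_\omega$ belongs to the first factor. Choose a generic linear form $\tau$ on $\mathcal X$ that is positive on the positive coroots. In the expansion of $\aleph$, the term on which $\tau$ is extremal in the second variable has coefficient $\pm1$, since $\sum_ww\varpi_j=0$. The Satake transform is triangular. Thus there is an $\omega_0$ such that $R_{\omega_0}$ is a nonzero scalar and $\tau(\omega)<\tau(\omega_0)$ for every other $\omega$ that occurs.

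Now $T_\omega P(g)$ is a sum of terms $P(u\omega'(p)g)$ with $u\in U$ and $\omega'\leq\omega$ in the dominance order. The value $\omega'=\omega$ occurs exactly once, with $u=1$. High in the cusp, $P$ is the sum of the translates of $F$ by the integral points of the torus. It thus involves only the characters $\chi_m$ with $m\in\{\pm1\}^r$, and its $\chi_\one$-component is a positive multiple of $F$. Translation by $\omega'(p)$ multiplies $m_j$ by $p^{\langle\alpha_j,\omega'\rangle}$, while $R_\omega$ preserves the character.

All these operators have bounded propagation. Hence there is a constant $Y_0$ such that on $UA(Y_0)$ the Fourier coefficient of $\aleph P$ at $m=(p^{\langle\alpha_j,\omega_0\rangle})_j$ is a fixed nonzero multiple of $F(\omega_0(p)g)$. For large $Y$ this function is supported in $UA(Y_0)$, and so $\norm{\aleph P}_2\gg\norm F_2=\norm f_2$.
\end{proof}

Fix $b\in\R_{>0}^r$, and let $\nu^0$ be the element of the open Weyl chamber conjugate to $L_b(0,0)$. Define $a_0$ by $a_0^{\alpha_j}=b_jT$, and let $\psi_\phi$ be the function \eqref{eq:psi} for $W=W_{\phi,\one}$.

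\begin{prop}\label{prop:mass}
Let $\Omega_0$ be a neighborhood of $\nu^0$, and let $\cA_0=\theta_2(hD)\theta_1(x)$ with cutoffs $\theta_1,\theta_2$ that equal $1$ near $0$. Then
\[
\sum_{\mu_\phi\in iT\Omega_0}\norm{\cA_0\psi_\phi}_2^2\gg T^r.
\]
\end{prop}

\begin{proof}
Let $\theta\in C_c^\infty(B_\epsilon)$ have norm $1$. In orthonormal coordinates put $f_q(x)=\theta(x)e^{i\langle q,x\rangle}$ for $q\in\Z^r$ with $|q|\leq\epsilon T$. By Lemma~\ref{lem:poincare}, $\sum_\phi|\langle\psi_\phi,f_q\rangle|^2\gg1$ with a constant independent of $\epsilon$. The same lemma and \eqref{eq:toda} give
\[
\sum_{\phi\in\cB}\bigl|P_i(\mu_\phi/iT)-P_i(\nu^0)\bigr|^2|\langle\psi_\phi,f_q\rangle|^2\ll\norm{(\mathcal H_i-P_i(\nu^0))^*f_q}_2^2\ll\epsilon^2+O_\epsilon(h^2).
\]
If all the differences on the left are small, then a Weyl conjugate of $\mu_\phi/iT$ is close to $\nu^0$, so $\operatorname{Im}\mu_\phi$ is regular. The unitarity relation $-\overline{\mu_\phi}\in\Weyl\mu_\phi$ then forces $\mu_\phi$ to be purely imaginary, and $\mu_\phi\in iT\Omega_0$. For small fixed $\epsilon$ we conclude that
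\[
\sum_{\mu_\phi\in iT\Omega_0}|\langle\psi_\phi,f_q\rangle|^2\gg1.
\]
We sum over the $\asymp T^r$ values of $q$. Since $\cA_0^*f_q=f_q+O(h^\infty)$, Parseval's identity gives $\sum_q|\langle\psi_\phi,f_q\rangle|^2\ll\norm{\cA_0\psi_\phi}_2^2+h\norm{\psi_\phi}^2$. We may assume that $\Omega_0$ is bounded, and then \eqref{eq:kernel} gives
\begin{equation}\label{eq:psimass}
\sum_{\mu_\phi\in iT\Omega_0}\norm{\psi_\phi}^2\ll T^r.
\end{equation}
The proposition follows.
\end{proof}

We can now prove the lower bounds of Theorems~\ref{thm:main}, \ref{thm:comparison} and \ref{thm:G2}. Take $b$ and $\Omega_0$ so small that the forms in Proposition~\ref{prop:mass} belong to $\cB(T)$. As $\delta(a_0)\asymp T^{2c+N}$, we have
\begin{equation}\label{eq:supfrompsi}
\norm\phi_\infty^2\geq\norm{W_{\phi,\one}}_\infty^2\gg T^{2c+N}\sup_B|\psi_\phi|^2.
\end{equation}
Since $\norm{\cA_0\psi_\phi}_2\ll\norm{\psi_\phi}\ll\sup_B|\psi_\phi|$, the proposition gives $\sum_{\phi\in\cB(T)}\norm\phi_\infty^2\gg T^{d+2c}$. This is the lower bound in \eqref{eq:main}.

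If $-1\in\Weyl$, we use \eqref{eq:odd} instead. The error term of Lemma~\ref{lem:peak} is negligible by \eqref{eq:psimass}, and so, for any $b\in\R_{>0}^r$ and any small $\Omega_0$,
\begin{equation}\label{eq:lowerodd}
\sum_{\mu_\phi\in iT\Omega_0}\norm\phi_\infty^2\gg T^{d+2c+r/3}.
\end{equation}
This is the improved lower bound of Theorem~\ref{thm:main}. For $G_2$ every regular $\nu^0$ arises from some $b$. Indeed, in the notation of Proposition~\ref{prop:G2}, the ratio $P_2/P_1^3=\frac1{54}\cos^23\vartheta$ lies in $(0,\frac1{54})$ on regular elements of $\fa$. At $\xi=0$ the ratio $H_2/H_1^3=4u^2(u+v)/(6u+2v)^3$ takes every value in this interval with $u,v>0$, and we can then scale $b$. Choosing $\nu^0$ in the interior of $\Omega$, we obtain the lower bound of Theorem~\ref{thm:G2} from \eqref{eq:lowerodd}.

Finally, conjugation by the adjoint torus and the uniqueness of $W_\mu$ give
\[
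W_{\phi,m}(a)=\rho_\phi(m)W_{\mu_\phi}(|m|a)
\]
for some $\rho_\phi(m)\in\C$, where $|m|a$ has coordinates $|m_j|y_j$. Thus $\norm\phi_\infty/\norm{W_{\mu_\phi}}_\infty\geq|\rho_\phi(\one)|$. For the forms of Proposition~\ref{prop:mass}, the domain in \eqref{eq:normalization} contains $a_0\exp(B)$, whence $|\rho_\phi(\one)|^2\gg T^N\norm{\psi_\phi}^2$. The sum of these numbers is $\gg T^d$, which is the lower bound of Theorem~\ref{thm:comparison}.

\subsection{Estimation from above}

By Lemma~\ref{lem:decay}(a), it suffices to bound $\phi(ua)$ for $1/2\leq y_j\leq CT$. There $D(a)\ll T^{d+2c}$, so \eqref{eq:kernel} gives the last statement of Theorem~\ref{thm:main}. We cover this region by $O((\log T)^r)$ sets $\cN_1(a)$, with $\log a$ in a fixed lattice. For every $t>0$ the sum of $Z(a)^{-t}$ over their centers is $O_t(1)$. Hence Proposition~\ref{prop:box} and Lemma~\ref{lem:roots} give
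\[
\sum_{\phi\in\cB(T)}\norm\phi_\infty^2\ll T^{d+2c+r}\bigl(1+T^{-\ell}(\log T)^r\bigr)\ll T^{d+2c+r}.
\]
This completes the proof of Theorem~\ref{thm:main}.

Now assume that $\ell>r$, and fix $\epsilon>0$ with $(1-\epsilon)\ell>r+\epsilon$. Call a set of the covering \emph{high} if $Z(a)\leq T^{1-\epsilon}$. Let $M_\phi$ be the supremum of $|\phi|$ outside the high sets. Proposition~\ref{prop:box} gives
\begin{equation}\label{eq:low}
\sum_{\phi\in\cB(T)}M_\phi^2\ll T^{d+2c-\epsilon}.
\end{equation}
On the high sets we have $y_j\gg T^\epsilon$, and Lemma~\ref{lem:decay}(c) applies. Therefore
\begin{equation}\label{eq:high}
\norm\phi_\infty\leq\norm{W_{\mu_\phi}}_\infty\sum_{|m_j|\ll T^{1-\epsilon}}|\rho_\phi(m)|+M_\phi+O(e^{-c_0T}).
\end{equation}

For Theorem~\ref{thm:comparison} it is enough to sum over $\cB'=\cB(T)\setminus\cB(T/2)$. For these forms, \eqref{eq:normalization} and Lemma~\ref{lem:decay}(a) imply $\norm{W_{\mu_\phi}}_\infty^2\gg T^{2c}(\log T)^{-r}$. By \eqref{eq:low}, the last two terms of \eqref{eq:high} are therefore negligible. Next, \eqref{eq:normalization} expresses $|\rho_\phi(m)|^2T_\mu^{2c}$ as the integral of $|W_{\phi,m}|^2$ over the set where all $|m_j|y_j\geq T_\mu/\log T_\mu$. For the $m$ in \eqref{eq:high} this set lies in $A(1)$. So \eqref{eq:kernel} and Lemma~\ref{lem:decay}(b) give
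\[
\sum_{\phi\in\cB'}|\rho_\phi(m)|^2\ll T^{r-2c}\int_{\norm{my}\leq CT}\delta(a)\,da\ll T^d\prod_{j=1}^r|m_j|^{-k_j}.
\]
Since $k_j\geq\ell+2>2$, Minkowski's inequality yields $\sum_{\phi\in\cB'}(\sum_m|\rho_\phi(m)|)^2\ll T^d$. This completes the proof of Theorem~\ref{thm:comparison}.

For Theorem~\ref{thm:G2} we rescale $\Omega$ so that the forms in question belong to $\cB(T)$. By \eqref{eq:low} it remains to treat a high set $\cN_1(a)$. There the sum in Lemma~\ref{lem:decay}(c) has $O(Z(a))$ terms. For each of them, Proposition~\ref{prop:G2} and \eqref{eq:kernel} give
\[
\sum_{\mu_\phi\in iT\Omega}\sup_{\cN_1(a)}|W_{\phi,m}|^2\ll T^{2/3}\,T^2\delta(a)\ll T^{56/3}Z(a)^{-6},
\]
because $\delta(a)=y_1^{10}y_2^6$. By Minkowski's inequality the set contributes $O(T^{56/3}Z(a)^{-4})$, and the sum over all high sets is $O(T^{56/3})$. As $56/3=8+32/3$, the proof of Theorem~\ref{thm:G2} is complete.

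\subsection{The Jacquet--Whittaker function for \texorpdfstring{$\mathrm{GL}(n)$}{GL(n)}}\label{sec:chebyshev}

Let $\G=\mathrm{SL}_n$ and $\mu=iT\nu$, with $\nu$ in a compact set of regular elements. Let $a_0$ have coordinates $y_j=T$, and put $\psi(x)=T^{N/2}(\delta^{-1/2}\mathcal W_\mu)(a_0e^x)$ and $\sigma=\sum_jj\alpha_j$. Stade's formula \cite{Sta}, which is valid for $s>0$ (see \cite{BHM}), together with Stirling's formula gives
\[
\int_\fa|\psi(x)|^2e^{s\sigma(x)}\,dx\asymp_s1.
\]
Consider the case $s=1$. By \eqref{eq:agmon}, whose proof for a Whittaker function is valid on all of $A$, the region where some $\alpha_j(x)$ exceeds a large constant is negligible. By the case $s=1/2$, the region $\sigma(x)<-R$ contributes $O(e^{-R/2})$. What remains is compact. Thus $\psi$ has $L^2$-norm $O(1)$ on every fixed compact set, and norm $\gg1$ on one of them. Since $k_j\geq j$, this also shows that $\mathcal W_\mu$ satisfies \eqref{eq:normalization} up to a bounded factor.

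Now fix $\nu_l=2\cos\vartheta_l$ with $\vartheta_l=(2l-1)\pi/(2n)$, and let $T\to\infty$. Every semiclassical measure of $\psi$ is nonzero and supported on $\Lambda=\Lambda_{\one,\nu}$, and its support is invariant under the flows of the $H_i$ \cite{Zw}. These flows act transitively on $\Lambda$ \cite{Ko2,Mo}. Hence the support is all of $\Lambda$, and $\norm{\cA_0\psi}_2\gg1$ at each point of $\Lambda$.

After a translation of $x$, the matrix $L(x,\xi)$ is symmetric tridiagonal with diagonal $\xi$ and off-diagonal entries $e^{x_j-x_{j+1}}$. Take $x_0=0$ and $\xi_0=(1,0,\dots,0,-1)$. The vectors $f_l(j)=\cos((j-\frac12)\vartheta_l)$ satisfy $f_l(0)=f_l(1)$ and $f_l(n+1)=-f_l(n)$. They are therefore eigenvectors of $L(x_0,\xi_0)$ with eigenvalues $\nu_l$, and $(x_0,\xi_0)\in\Lambda$. Since $\cos n\vartheta_l=0$, we also have
\[
f_l(j)^2+f_l(n+1-j)^2=1.
\]
Let $\fa'$ be the space of vectors $v$ with $\sum_jv_j=0$ and $v_j=v_{n+1-j}$. It has dimension $k=\lfloor(n-1)/2\rfloor$. For $v\in\fa'$ we get $\sum_jv_jf_l(j)^2=0$ for every $l$. By first order perturbation theory, $(0,v)$ is tangent to $\Lambda$, so the Hessian of $S$ at $\eta_0$ annihilates $\fa'$.

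The involution $\iota(v)=(-v_n,\dots,-v_1)$, applied to both $x$ and $\xi$, changes the sign of the spectrum of $L$. It preserves $\Lambda$ and fixes $(x_0,\xi_0)$, so $S\circ\iota=S$. The $(-1)$-eigenspace of $\iota$ is $\fa'$. Hence, for $\zeta'\in\fa'$ and $\zeta''\perp\fa'$, the function $S(\eta_0+\zeta'+\zeta'')$ is even in $\zeta'$, and it differs from an affine function by $O(|\zeta'|^4+|\zeta''|^2)$. Lemma~\ref{lem:peak} with $\beta=k/4$ gives $\sup_B|\psi|\gg T^{k/4}$. Since $|\mathcal W_\mu(a_0e^x)|\asymp T^c|\psi(x)|$ on $B$, Theorem~\ref{thm:chebyshev} follows.

\end{document}
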